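\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{introdefn}{Definition}
\newtheorem*{question}{Question}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\title[The Family Completion Theorem for Bordism]{The Family Completion Theorem for Equivariant Complex Bordism}
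\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the completion theorem for equivariant complex bordism, with no derived functors, for every family of subgroups of every finite group. As consequences, Euler class torsion is always bounded, and the isotropy separation square is a pullback on coefficient rings.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

Completion theorems describe the equivariant cohomology of universal spaces in terms of commutative algebra. Let $G$ be a finite group and $\F$ a \textit{family}, that is, a nonempty set of subgroups closed under conjugation and passage to subgroups. Let $E\F$ be its universal space. Then $K_G^*(E\F)$ is the completion of $K_G^*$ at the ideal of classes which vanish on all members of $\F$. This is due to Atiyah and Segal \cite{AS} for the trivial family, and to Jackowski \cite{Jac} and Adams--Haeberly--Jackowski--May \cite{AHJM1} in general. There are versions for stable cohomotopy \cite{AHJM2} and, very recently, for tempered cohomology \cite{Tok}.

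The corresponding problem for tom Dieck's equivariant complex bordism $MU_G$ \cite{tD} has been studied since the 1970s. For the trivial family, the theorem was proved for abelian groups by L\"offler \cite{Lof} and Comeza\~na--May \cite{CM}, and for products of unitary groups by Schwede \cite{SchChern}. Greenlees--May \cite{GM} and La Vecchia \cite{LV} proved a derived version for all compact Lie groups, in which the completion is replaced by a local homology spectral sequence. S.~Kriz \cite{SK} obtained an underived version for certain modules over $MU_G$. Other families enter the calculations of $MU_G^*$ for finite abelian groups \cite{AK} and for $\Sigma_3$ \cite{HKL}.

As far as we know, it has remained open whether the theorem of Adams, Haeberly, Jackowski and May holds for $MU_G$. Their proof rests on the Artin--Rees lemma, and $MU_G^*$ is not Noetherian. For nonabelian $G$ the ring is also largely unknown.

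\subsection{Main Results}

We settle this problem for all finite groups and all families. Write
\[
J_\F=\bigcap_{H\in\F}\ker\left(\Res_H^G\colon MU_G^*\to MU_H^*\right).
\]

\begin{introdefn}[Definition \ref{def:completion}]
The \textit{completion theorem holds for $(G,\F)$} if, for every finite $G$-spectrum $X$, the map
\[
\{MU_G^*(X)/J_\F^m\, MU_G^*(X)\}_m\longrightarrow \{MU_G^*(X\wedge E_+)\}_E
\]
is an isomorphism of pro-modules, where $E$ runs over the finite subcomplexes of $E\F$.
\end{introdefn}

\begin{introthm}[Theorem \ref{thm:main}]
The completion theorem holds for every finite group $G$ and every family $\F$. In particular,
\[
MU_G^*(X)^\wedge_{J_\F}\cong MU_G^*(X\wedge E\F_+)
\]
for all finite $G$-spectra $X$. The $J_\F$-adic topology is also defined by a finitely generated ideal $\fa_\F$, with one explicit generator for each subgroup not in $\F$.
\end{introthm}

Our interest is in the nontrivial families. Graph subgroups give a description of the characteristic classes of equivariant bundles with finite structure group (Corollary \ref{cor:bundles}). The families attached to representations give structural information about $MU_G^*$ itself.

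\begin{introthm}[Theorem \ref{thm:euler}, Corollary \ref{cor:square}]
Let $G$ be a finite group, $V$ a complex representation, and $X$ a finite $G$-spectrum. A single power of the Euler class $e(V)$ kills all $e(V)$-power torsion in $MU_G^*(X)$. If $G\neq1$, $\mathcal P$ is the family of proper subgroups, and $e$ is the Euler class of the reduced regular representation, then
\[
MU_G^*\cong MU_G^*[e^{-1}]\times_{MU_G^*(E\mathcal P_+)[e^{-1}]}MU_G^*(E\mathcal P_+).
\]
\end{introthm}

For $G=C_p$ this is the pullback square of tom Dieck and Kriz \cite{tD,Kr}.

Our starting point is an argument which Sun \cite[\S4.1]{Sun} uses for free Tambara functors. Norms force the restriction maps of a Tambara functor to be integral, and Frobenius reciprocity converts this into control over transferred classes. By induction on subgroups, Sun concludes that the restriction maps of a free Tambara functor are finite. The even bordism rings $R_H=MU_H^{2*}$ also form a Tambara functor. For them Sun's conclusion fails whenever $G$ is nonabelian (Proposition \ref{prop:notfinite}), but the argument can still be applied to one prime or one element at a time. Let $N$ be the normalizer of $H$, and let $\varepsilon_H\in R_N$ be the Euler class of the complement of the $H$-fixed vectors in the regular representation of $N$.

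\begin{introthm}[Theorem \ref{thm:support}, Corollary \ref{cor:transfer}]
Every prime of $R_G$ comes from the geometric fixed points of a subgroup, which is unique up to conjugacy. If $H\notin\F$, then for every $m$ there is a $k$ such that
\[
\Tr_N^G\left(\varepsilon_H^k\, MU_N^*(X)\right)\subseteq\fa_\F^m\, MU_G^*(X)
\]
for all $G$-spectra $X$.
\end{introthm}

Theorem C lets us work near one subgroup $H$ at a time. There we meet the geometric fixed points $\Phi^HMU_N$, which are infinitely generated over $MU_{N/H}$ as soon as $H\ne1$. This difficulty does not arise for the trivial family. We overcome it in \S\ref{sec:fixed} by showing that the infinitely many Grassmannians which make up $\Phi^HMU_N$ are governed by finitely many flag varieties. Together with a finiteness theorem for tori (\S\ref{sec:tori}), this yields our substitute for the Artin--Rees lemma.

\begin{introthm}[Theorem \ref{thm:detect}]
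For every finite $G$-spectrum $X$ there is a finite subcomplex $E\subseteq E\F$ such that $MU_G^*(X)\to MU_G^*(X\wedge E_+)$ is injective on the $\fa_\F$-power torsion.
\end{introthm}

We treat only finite groups, because there are no norms along inclusions of infinite index. The first obstacle to an extension is the following.

\begin{question}
If $G$ is a compact Lie group, does every prime of $R_G$ come from the geometric fixed points of a closed subgroup?
\end{question}

\subsection{Acknowledgements}

Besides Sun's argument, we borrow several ideas. Norms were first used in the completion problem by Greenlees and May \cite{GM}. Supports of primes imitate Segal \cite{Seg}, and the pushforward from a flag manifold comes from \cite{AS}. The strata in \S\ref{sec:tori} are those of Hausmann and Meier \cite{HM}; see also \cite{Li} for related work on Landweber exactness. The splittings in \S\ref{sec:fixed} are equivariant forms of motivic decompositions due to Karpenko \cite{Kar} and Chernousov--Merkurjev \cite{ChM}. Theorem D is in the spirit of the detection theorem of Henn, Lannes and Schwartz \cite{HLS}.

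\section{Review of Equivariant Bordism}

\subsection{Euler Classes and Gysin Maps}

Throughout, $G$ is a finite group. Tori and unitary groups appear as tools, so in this section $K$ is any compact Lie group. Subgroups are closed and representations are unitary. A $K$-spectrum is \textit{finite} if it lies in the thick subcategory generated by the orbits. Compact smooth $K$-manifolds are finite $K$-CW complexes \cite{Ill}. Finiteness is preserved by restriction, induction, smash products, geometric fixed points and the duality functor $D$.

We abbreviate
\[
h_K(X)=\bigoplus_n MU_K^n(X),\qquad R_K=\bigoplus_n MU_K^{2n},\qquad L=MU^*.
\]
Thus $R_K$ is a commutative ring and $h_K(X)$ is an $R_K$-module. Completions are formed degreewise and comodules are graded. Otherwise we ignore gradings; in particular, prime ideals need not be homogeneous. A module has \textit{bounded $x$-torsion} if one power of $x$ kills all of its $x$-power torsion.

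We use the following standard properties, for which see \cite{tD,LMS,GM} and \cite[\S6.1]{SchGlobal}.

\begin{enumerate}
\item A homomorphism $\alpha\colon K'\to K$ induces a map of ring spectra $\alpha^*MU_K\to MU_{K'}$, which is an equivalence if $\alpha$ is injective. The structure below is natural for these maps.

\item A complex $K$-vector bundle $\xi$ over a finite $K$-complex $E$ has a Thom isomorphism and a multiplicative Euler class $e(\xi)$. Under the Thom isomorphism, the map of Thom spectra $E^{-\xi}\to E_+$ induces multiplication by $e(\xi)$. For every $X$ there is an exact Gysin sequence
\[
\cdots\to h_K(X\wedge E_+)\xrightarrow{e(\xi)}h_K(X\wedge E_+)\to h_K(X\wedge S(\xi)_+)\to\cdots.
\]
If $V$ is a representation with $V^K\neq0$, then $e(V)=0$.

\item A proper equivariant morphism $q\colon P\to P'$ of smooth quasi-projective complex varieties has a Gysin map $q_!\colon h_K(X\wedge P_+)\to h_K(X\wedge P'_+)$. It is natural in $X$, satisfies the projection formula, and commutes with restriction to invariant open subsets of $P'$. If $q$ is a closed embedding, then $q_!$ and restriction to $P'\setminus P$ fit into a long exact sequence.
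\end{enumerate}

\begin{lem}\label{lem:nilpotent}
Let $E$ be a finite $K$-complex whose cells have orbit types $K/K_1,\dots,K/K_r$, listed with multiplicity. Then $\prod_i\ker(\Res^K_{K_i})$ annihilates $h_K(X\wedge E_+)$ for every $X$.
\end{lem}

\begin{proof}
The ring $MU_K^*$ acts on $h_K(X\wedge K/K_{i+})=h_{K_i}(X)$ through restriction. Now induct on the number of cells.
\end{proof}

\subsection{The Coefficient Rings}

Put
\[
\Phi_K=R_K[e(V)^{-1}: V^K=0].
\]
For any $MU_K$-module spectrum, inverting these classes in its $K$-equivariant homotopy groups gives the homotopy groups of its geometric fixed points. When $K$ is finite, we write $\rho_K$ and $\bar\rho_K$ for the regular and reduced regular representations, and it suffices to invert $e(\bar\rho_K)$. The Euler class of a character $\chi$ is written $e_\chi$.

\begin{thm}[{\cite[Theorem 5.3]{Com}, \cite{tD,Sin}}]\label{thm:abelian}
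Let $A$ be an abelian compact Lie group. Then $MU_A^*$ is a free $L$-module concentrated in even degrees, and
\[
\Phi_A=L[e_\chi^{\pm1},b_{\chi,i}:\chi\neq1,\ i\geq1].
\]
Automorphisms of $A$ permute these generators through their action on the characters $\chi$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{SchChern}}]\label{thm:chern}
There are classes $c_1,\dots,c_n\in R_{U(n)}$ whose restrictions to the diagonal torus are the elementary symmetric polynomials in the Euler classes of the $n$ coordinate characters.
\end{thm}

The ring $R_K$ is $\pi_0^K$ of the periodic bordism spectrum, which is strictly commutative \cite[\S6.1]{SchGlobal}. Hence the rings $R_H$ for $H\le G$ form a Tambara functor \cite{Brun}. All restriction maps of a Tambara functor are integral (\cite[Proposition 5.1]{Tam}; see also \cite[\S4.1]{Sun}), so we have:

\begin{lem}\label{lem:integral}
For $H'\leq H\leq G$, the ring map $\Res_{H'}^H\colon R_H\to R_{H'}$ is integral.
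\end{lem}

For a $G$-spectrum $X$, the transfer $\Tr_H^G\colon h_H(X)\to h_G(X)$ satisfies the double coset formula and both forms of Frobenius reciprocity:
\[
\Tr_H^G(\Res_H^G(a)\,z)=a\Tr_H^G(z),\qquad \Tr_H^G(y\Res_H^G(w))=\Tr_H^G(y)\,w.
\]
Here $a\in R_G$, $y\in R_H$, $z\in h_H(X)$ and $w\in h_G(X)$.

\section{Prime Ideals and Transfers}\label{sec:primes}

\subsection{The Support of a Prime}

Let $H\le G$ have normalizer $N$. Let $V_H$ be the orthogonal complement of $\rho_N^H$ in $\rho_N$, and put $\varepsilon_H=e(V_H)\in R_N$. For $K\le N$ we have $\dim V_H^K=[N:K]-[N:KH]$, so
\begin{equation}\label{eq:VH}
V_H^K=0\iff H\le K.
\end{equation}
Thus $\varepsilon_H$ restricts to zero on every subgroup of $N$ not containing $H$, and it maps to a unit of $\Phi_H$.

\begin{defn}
A prime of $R_G$ is \textit{supported at $H$} if it is the preimage of a prime under $R_G\to R_H\to\Phi_H$. For a family $\F$, let $\fa_\F\subseteq R_G$ be the ideal generated by the classes
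\[
f_H=\Tr_{N_G(H)}^G(\varepsilon_H),\qquad H\notin\F.
\]
\end{defn}

\begin{lem}\label{lem:doublecoset}
Let $N=N_G(H)$, $y\in R_N$, and $f=\Tr_N^G(\varepsilon_Hy)$.
\begin{enumerate}
\item $\Res_K^Gf=0$ unless $K$ contains a conjugate of $H$. In particular, $\fa_\F\subseteq J_\F$.
\item If $y$ maps to a unit of $\Phi_H$, then $f$ lies in no prime supported at $H$.
\end{enumerate}
\end{lem}

\begin{proof}
In the double coset formula for $\Res_K^Gf$, the term indexed by $KgN$ is a transfer of a conjugate of $\Res^N_{N\cap g^{-1}Kg}(\varepsilon_Hy)$. This vanishes unless $H\le g^{-1}Kg$, which proves (a). For $K=H$ only the double coset $N$ remains. Hence $\Res_H^Gf=\Res_H^N(\varepsilon_Hy)$, which maps to a unit of $\Phi_H$ under the hypothesis of (b).
\end{proof}

\begin{thm}\label{thm:support}
Every prime $\fp$ of $R_G$ is supported at a subgroup $H$, which is unique up to conjugacy. Moreover, $\fa_\F\subseteq\fp$ if and only if $H\in\F$.
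\end{thm}

\begin{proof}
Choose $H$ minimal such that $\fp$ is the preimage of a prime $\fq$ of $R_H$. Suppose that $e(\bar\rho_H)\in\fq$. By the Gysin sequence, $\fq$ contains the kernel of $R_H\to h_H(S(\bar\rho_H)_+)$. All isotropy groups of $S(\bar\rho_H)$ are proper. By Lemma \ref{lem:nilpotent} and primality, $\fq$ therefore contains the kernel of $R_H\to R_K$ for some $K\lneq H$. This map is integral, so lying over shows that $\fq$ is the preimage of a prime of $R_K$. This contradicts minimality. Hence $e(\bar\rho_H)\notin\fq$, and $\fp$ is supported at $H$.

By Lemma \ref{lem:doublecoset}(b), $f_H\notin\fp$. If $\fp$ is also supported at $K$, then $\Res_K^Gf_H\ne0$, so $K$ contains a conjugate of $H$. Uniqueness follows by symmetry. If $H\notin\F$, then $f_H\in\fa_\F\setminus\fp$. If $H\in\F$, then $\fa_\F$ restricts to zero on $H$, and so lies in $\fp$.
\end{proof}

\subsection{A Substitute for Finite Restriction Maps}

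\begin{cor}\label{cor:radical}
Let $K\le G$, and suppose that $x\in R_K$ restricts to zero on every subgroup of $K$ belonging to $\F$. Then a power of $x$ lies in $\fa_\F R_K$.
\end{cor}

\begin{proof}
Let $\fq$ be a prime of $R_K$ containing $\fa_\F R_K$. By Theorem \ref{thm:support} for $K$, it is supported at some $H\le K$. Its preimage in $R_G$ is supported at $H$ and contains $\fa_\F$, so $H\in\F$. Then $\Res^K_Hx=0$, and hence $x\in\fq$.
\end{proof}

\begin{cor}\label{cor:transfer}
Let $H\notin\F$ and $N=N_G(H)$. There is a $d$ such that
\[
\Tr_N^G\left(\varepsilon_H^{dm}\,h_N(X)\right)\subseteq\fa_\F^m\,h_G(X)
\]
for all $m$ and all $G$-spectra $X$.
\end{cor}

\begin{proof}
No member of $\F$ contains $H$, so Corollary \ref{cor:radical} gives $\varepsilon_H^d\in\fa_\F R_N$ for some $d$. Then $\varepsilon_H^{dm}\in\fa_\F^mR_N$, and Frobenius reciprocity applies.
\end{proof}

The restriction maps themselves are not finite, so we cannot hope to work with finitely generated modules over $MU_G^*$.

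\begin{prop}\label{prop:notfinite}
If $G$ is nonabelian, then $MU_H^*$ is not a finitely generated $MU_G^*$-module for some $H\le G$.
\end{prop}

\begin{proof}
A minimal nonabelian subgroup of $G$ is solvable, so it has a normal subgroup $H$ of prime index. This $H$ is abelian and not central in that subgroup. Hence there are $g\in N_G(H)$ and a character $\chi_0$ of $H$ with $g\chi_0\ne\chi_0$.

Suppose $y_1,\dots,y_r$ generate $MU_H^*$ over $MU_G^*$. Both the image of $MU_G^*$ and $e(\bar\rho_H)$ are fixed by $g$. So the $y_j$ generate $\Phi_H$ over its $g$-invariant subring, and every element $gy-y$ of $\Phi_H$ lies in the ideal generated by the $gy_j-y_j$. Choose $i$ such that no $b_{\chi,i}$ occurs in any $y_j$. Extend the augmentation $L\to\Z$ to $\Phi_H$ by sending $b_{\chi_0,i}$ and all $e_\chi$ to $1$, and the other generators to $0$. This map kills every $gy_j-y_j$, but not $gb_{\chi_0,i}-b_{\chi_0,i}$, a contradiction.
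\end{proof}

\section{Bounded Torsion for Tori}\label{sec:tori}

In this section $T$ is a torus and $R=R_T$. We show that the bordism of a finite $T$-spectrum has bounded $e_\chi$-torsion for every character $\chi$.

\subsection{Comodules and Their Strata}

For $B\le T$, let $\fk_B$ be the kernel of $R\to R_B$. Let $S_B\subseteq R$ be the multiplicative set generated by the $e_\chi$ with $\chi|_B\neq1$.

\begin{lem}\label{lem:kernels}
Let $B\le T$.
\begin{enumerate}
\item If $\chi$ is a character of $B$ of infinite order, then
\[
0\to R_B\xrightarrow{e_\chi}R_B\to R_{\ker\chi}\to0
\]
is a split exact sequence of $L$-modules.
\item $R/\fk_B=R_B$, and $\fk_B$ is generated by a regular sequence of Euler classes of characters trivial on $B$. Also $S_B^{-1}R_B=\Phi_B$.
\item $\fk_{B\cap\ker\chi}=\fk_B+(e_\chi)$ for every character $\chi$ of $T$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), $\chi$ is surjective, so $S(\chi)=B/\ker\chi$. The Gysin sequence is short exact by evenness and split by freeness (Theorem \ref{thm:abelian}). For (b), apply (a) successively to a basis of the characters of the torus $T/B$, and note that every character of $B$ extends to $T$.

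For (c), let $z_1,z_2$ be the coordinates of $(S^1)^2$. By (b), $e_{z_1z_2^{-1}}\in(e_{z_1},e_{z_2})$. Pulling back, we see that the characters of $T$ whose Euler classes lie in a given ideal form a group. The characters trivial on $B\cap\ker\chi$ are generated by $\chi$ and those trivial on $B$. With (b), this gives $\fk_{B\cap\ker\chi}\subseteq\fk_B+(e_\chi)$. The other inclusion is clear.
\end{proof}

Let $\Gamma=\pi_*^T(MU_T\wedge MU_T)$. Then $(R,\Gamma)$ is a flat Hopf algebroid; see \cite{Hau}, \cite[\S1.1]{HM} and \cite{Gro}. It receives a map from $(L,MU_*MU)$. Each orbit $T/B$ is a product of circles $S(\chi)$, so complex representation spheres generate the finite $T$-spectra as a thick subcategory. By flatness and the Thom isomorphism, it follows that
\begin{equation}\label{eq:kunneth}
\Gamma\otimes_R\pi_*^T(MU_T\wedge X)\cong\pi_*^T(MU_T\wedge MU_T\wedge X)
\end{equation}
for finite $X$. Hence $h_T(X)=\pi_*^T(MU_T\wedge DX)$ is naturally a comodule.

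The two units $R\to\Gamma$ agree on $e_\chi$ up to an invertible factor, namely the ratio of two Thom classes. So if $M$ is a comodule and $g$ is a product of Euler classes, then $gM$, $M/gM$ and $S_B^{-1}M$ are comodules. We call a comodule \textit{finitely presented} if its underlying module is.

By a \textit{Landweber ideal} we mean an ideal $(p,v_1,\dots,v_{n-1})\subseteq L$ with $p$ prime and $1\le n<\infty$, or the zero ideal. These are invariant primes generated by regular sequences. The Landweber filtration theorem \cite{Lan1,Lan2} says that a finitely presented $MU_*MU$-comodule has a finite filtration by subcomodules whose quotients are shifts of $L/I$, for various Landweber ideals $I$.

\begin{lem}\label{lem:landweber}
Let $M$ be a finitely presented $\Gamma$-comodule killed by $\fk_B$. Then $S_B^{-1}M$ has a finite filtration by subcomodules whose quotients are shifts of $\Phi_B/I\Phi_B$, for Landweber ideals $I$.
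\end{lem}

\begin{proof}
Since Euler classes are invariant up to units, $S_B^{-1}M$ is a comodule over the Hopf algebroid $(\Phi_B,\Gamma_B)$, where
\[
\Gamma_B=\Phi_B\otimes_R\Gamma\otimes_R\Phi_B=\Gamma\otimes_R\Phi_B.
\]
Taking $X=D(T/B_+)$ in \eqref{eq:kunneth} and inverting $S_B$ identifies $\Gamma_B$ with $\pi_*(\Phi^BMU_B\wedge\Phi^BMU_B)$. The ring spectrum $\Phi^BMU_B$ receives a ring map from $MU$, and its homotopy $\Phi_B$ is a nonzero free $L$-module. It is thus a wedge of suspensions of $MU$, and
\[
\Gamma_B=\Phi_B\otimes_LMU_*MU\otimes_L\Phi_B.
\]
Base change of a flat Hopf algebroid along a faithfully flat ring map induces an equivalence of comodule categories \cite{Hov}. Therefore $S_B^{-1}M\cong\Phi_B\otimes_LM_0$ for an $MU_*MU$-comodule $M_0$, which is finitely presented by faithful flatness. Now tensor a Landweber filtration of $M_0$ with $\Phi_B$.
\end{proof}

\begin{lem}\label{lem:basic}
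Let $I$ be a Landweber ideal and $Q=R_B/IR_B$. Then $Q$ has bounded $e_\chi$-torsion for every $\chi$, and a single element of $S_B$ kills all $S_B$-torsion in $Q$.
\end{lem}

\begin{proof}
Let $\chi$ be a character of $B$. If it has infinite order, then $e_\chi$ is a nonzerodivisor on $Q$ by Lemma \ref{lem:kernels}(a).

Suppose $\chi$ has finite order $m$. The $m$-series $[m](x)=\sum a_ix^i$ of the universal formal group law is nonzero over the domain $L/I$. Indeed, it is a composite of series with leading terms $m'x$, where $m'\ne0$ in $L/I$, or $v_nx^{p^n}$. Let $d$ be least with $a_d\notin I$.

Let $z$ be the identity character of $S^1$. Since $R_{S^1}/(e_z)=L$, we can write
\[
e_{z^m}=\sum_{i\le d}a_ie_z^i+e_z^{d+1}w,\qquad w\in R_{S^1},
\]
where the coefficients are identified by mapping to $MU^*(BS^1)=L[[x]]$. Pulling back along $\chi$ gives $a_de_\chi^d=-e_\chi^{d+1}\chi^*w$ in $Q$. If $e_\chi^ky=0$ with $k>d$, it follows that $a_de_\chi^{k-1}y=0$. As $Q$ is free over $L/I$, we get $e_\chi^{k-1}y=0$. So $e_\chi^d$ kills all $e_\chi$-power torsion.

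The group $B$ has finitely many nontrivial characters of finite order. The product of the corresponding powers $e_\chi^d$ kills all $S_B$-torsion.
\end{proof}

\subsection{Induction on Subgroups}

A module is \textit{pseudo-coherent} if it has a resolution by finitely generated free modules. We recall two facts about an exact sequence $0\to M''\to M\to M'\to0$ \cite[Theorem 2.1.2]{Gl}. If two of its terms are pseudo-coherent, then so is the third. If $M$ is finitely presented and $M'$ is pseudo-coherent, then $M''$ is finitely presented.

\begin{defn}
An $R$-module is \textit{tame} if it is pseudo-coherent and has bounded $e_\chi$-torsion for every character $\chi$ of $T$.
\end{defn}

Bounded torsion passes to submodules and extensions. Hence extensions of tame modules are tame, and so are kernels of surjections between tame modules.

\begin{thm}\label{thm:tame}
Every finitely presented $\Gamma$-comodule is tame.
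\end{thm}

\begin{proof}
We prove the statement for finitely presented comodules $M$ killed by $\fk_B$, by induction on $B$. This is legitimate because closed subgroups satisfy the descending chain condition. The case $B=T$ is the theorem.

\smallskip
\noindent(1) \textit{If $S_B^{-1}M=0$, then $M$ is tame.}

Here $M$ is killed by a product $e_{\chi_1}\cdots e_{\chi_k}$ with all $\chi_i|_B\ne1$. We induct on $k$; if $k=0$, then $M=0$. The comodule $M/e_{\chi_1}M$ is finitely presented and is killed by $\fk_{B\cap\ker\chi_1}$, so it is tame by the induction on $B$. Hence $e_{\chi_1}M$ is finitely presented. It is killed by $e_{\chi_2}\cdots e_{\chi_k}$, so it is tame, and therefore so is $M$.

\smallskip
\noindent(2) \textit{For a Landweber ideal $I$, the image $\bar Q$ of $Q=R_B/IR_B$ in $\Phi_B/I\Phi_B$ is tame.}

The ring $Q$ is the quotient of $R$ by a regular sequence, by Lemma \ref{lem:kernels}(b) and the freeness of $R_B$ over $L$. The Koszul resolution and Lemma \ref{lem:basic} show that $Q$ is tame. Let $f\in S_B$ kill its $S_B$-torsion. Then $\bar Q\cong fQ$ as a module. This is the kernel of $Q\to Q/fQ$, whose target is tame by (1).

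\smallskip
\noindent(3) \textit{The general case.}

We induct on the length of a filtration of $S_B^{-1}M$ as in Lemma \ref{lem:landweber}. Length zero is (1). Otherwise, after a shift, there is a surjection of comodules $\phi\colon S_B^{-1}M\to\Phi_B/I\Phi_B$ whose kernel has a shorter filtration. Let $M'$ be the image of $M$ under $\phi$. It is finitely generated, so $gM'\subseteq\bar Q$ for some $g\in S_B$. The comodule $\bar Q/gM'$ is finitely presented by (2). It vanishes after inverting $S_B$, so it is tame by (1). Hence $M'\cong gM'$ is tame.

The kernel $M''$ of $M\to M'$ is therefore a finitely presented comodule, and $S_B^{-1}M''=\ker\phi$. By induction $M''$ is tame, and so $M$ is tame.
\end{proof}

\begin{cor}\label{cor:torus}
If $X$ is a finite $T$-spectrum, then $h_T(X)$ is tame.
\end{cor}

\begin{proof}
The cokernel of a map of tame comodules is finitely presented, hence tame. It follows that the image and the kernel are tame too. So the finite spectra $X$ with $h_T(X)$ tame form a thick subcategory. It contains the complex representation spheres.
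\end{proof}

\section{Extension to Geometric Fixed Points}\label{sec:fixed}

Fix $H\le G$, and write $N=N_G(H)$, $W=N/H$ and $\rho=\rho_N$. Bounded torsion passes to a colimit when the bound is uniform. Our aim is to find such a bound for the finite pieces of $\Phi^HMU_N$.

\subsection{A Splitting for Grassmannians}

Varieties may be disconnected, with components of different dimensions. For a vector bundle $\E$, let $\Gr(\E)=\coprod_c\Gr_c(\E)$ be the bundle of subspaces of all dimensions. The $H$-fixed points of a smooth projective $N$-variety form a smooth projective $W$-variety.

\begin{lem}\label{lem:split}
Let $P$ be a smooth projective $N$-variety, $\E$ an equivariant algebraic vector bundle on $P$, and $\E'$ an invariant subbundle. There is an isomorphism of ungraded groups
\[
h_W\left(Z\wedge\Gr(\E)^H_+\right)\cong h_W\left(Z\wedge(\Gr(\E')\times_P\Gr(\E/\E'))^H_+\right),
\]
natural in the $W$-spectrum $Z$.
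\end{lem}

\begin{proof}
Write $h(Y)=h_W(Z\wedge Y_+)$, and fix $c$. Let $O_a\subseteq\Gr_c(\E)^H$ be the open set of subspaces $C$ with $\dim(C\cap\E')\le a$. Then $U_a=O_a\setminus O_{a-1}$ is a smooth closed subvariety of $O_a$; call its inclusion $i$. Put
\[
P_a=(\Gr_a(\E')\times_P\Gr_{c-a}(\E/\E'))^H.
\]
We view the points of $P_a$ as pairs $(A,B)$ of subspaces of a fiber with $A\subseteq\E'\subseteq B$.

Consider $p\colon U_a\to P_a$, $C\mapsto(C\cap\E',C+\E')$. Before passing to fixed points, this is an affine bundle whose fiber consists of the complements of $\E'/A$ in $B/A$. An invariant Hermitian metric provides an equivariant section and a fiberwise linear contraction onto it. So $p$ is a $W$-homotopy equivalence.

Next consider the triples $(A,B,C)$ with $A\subseteq C\subseteq B$ and $\dim C=c$. They form a Grassmann bundle over $\Gr_a(\E')\times_P\Gr_{c-a}(\E/\E')$. Its $H$-fixed locus $\widetilde U_a$ is smooth and projective, with projections
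\[
p_a\colon\widetilde U_a\to P_a,\qquad q_a\colon\widetilde U_a\to\Gr_c(\E)^H.
\]
For any triple we have $\dim(C\cap\E')\ge a$, and equality forces $A=C\cap\E'$ and $B=C+\E'$. Thus $q_a$ maps $q_a^{-1}(O_a)$ isomorphically onto $U_a$. It follows that $(q_a)_!p_a^*$ restricts to $i_!p^*$ on $O_a$, and to zero on $O_{a-1}$.

We claim that the maps $(q_b)_!p_b^*$ induce an isomorphism
\[
\Psi_a\colon\bigoplus_{b\le a}h(P_b)\to h(O_a).
\]
This is trivial for $a=-1$. If $\Psi_{a-1}$ is an isomorphism, then $h(O_a)\to h(O_{a-1})$ is onto, since $\Psi_{a-1}$ factors through it. Hence
\[
0\to h(P_a)\xrightarrow{i_!p^*}h(O_a)\to h(O_{a-1})\to0
\]
is exact, and $\Psi_a$ is an isomorphism by the five lemma. Take $a=c$ and sum over $c$.
\end{proof}

\begin{defn}
For smooth projective $W$-varieties $Y$ and $Y'$, write $Y\preceq Y'$ if for some $r$ there is an injection of ungraded groups
\[
h_W(Z\wedge Y_+)\to h_W(Z\wedge Y'_+)^{\oplus r},
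\]
natural in the finite $W$-spectrum $Z$.
\end{defn}

This relation is transitive. It is preserved by taking the product with a third variety, which can be absorbed into $Z$. A finite disjoint union is $\preceq Y'$ if each of its terms is.

Let $\Omega$ be the $H$-fixed locus in the disjoint union of all partial flag varieties of $\rho$. Its points are the chains $0=A_0\subsetneq\dots\subsetneq A_l=\rho$ of $H$-invariant subspaces. It is a smooth projective $W$-variety.

\begin{prop}\label{prop:omega}
We have $\Gr(\rho^{\oplus m})^H\preceq\Omega$ for every $m$.
\end{prop}

\begin{proof}
Put $Y=\Gr(\rho)^H$. Lemma \ref{lem:split} over a point gives $\Gr(\rho^{\oplus m})^H\preceq Y\times\Gr(\rho^{\oplus(m-1)})^H$. Hence $\Gr(\rho^{\oplus m})^H\preceq Y^m$.

Let $P$ be a partial flag variety of $\rho$, with tautological bundles $A_1\subset\dots\subset A_l$. Apply Lemma \ref{lem:split} to $A_1\subseteq\rho$ over $P$, then to $A_2/A_1\subseteq\rho/A_1$ over $\Gr(A_1)$, and so on. We obtain
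\[
P^H\times Y\preceq\left(\Gr(A_1/A_0)\times_P\dots\times_P\Gr(A_l/A_{l-1})\right)^H.
\]
The fiber product parametrizes flags $A_\bullet$ together with subspaces $A_{j-1}\subseteq C_j\subseteq A_j$. Deleting repeated terms identifies each of its components, $N$-equivariantly, with a partial flag variety of $\rho$. Therefore $\Omega\times Y\preceq\Omega$. The flag $0\subsetneq\rho$ is an isolated fixed point of $\Omega$, so $Y^m\preceq\Omega\times Y^m\preceq\Omega$.
\end{proof}

\subsection{A Uniform Bound}

Choose an embedding $W\le U=U(n)$, and let $T\le U$ be the diagonal torus. We regard $U$-spaces as $N$-spaces through $N\to W\to U$.

\begin{thm}\label{thm:uniform}
Let $X$ be a finite $N$-spectrum, $Y$ a compact $T$-manifold, and $E=U\times_TY$. Let $\lambda$ be the line bundle on $E$ associated to a character $\chi$ of $T$. Then $h_N(X\wedge E_+)[\varepsilon_H^{-1}]$ has bounded $e(\lambda)$-torsion.
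\end{thm}

\begin{proof}
Consider the finite $W$-spectra $X_k=\Phi^HX\wedge E^{-k\lambda}$ and the natural maps $\cdots\to X_1\to X_0$. Call $b$ a \textit{bound} for a $W$-spectrum $M$ if the kernel of
\[
M_W^*(X_0)\to M_W^*(X_k)
\]
is the same for all $k\ge b$. Since the $X_k$ are finite, the spectra with bound $b$ are closed under suspensions, wedges, retracts and sequential homotopy colimits.

By \eqref{eq:VH}, the $K$-fixed points of $S^{\infty V_H}$ are $S^0$ if $H\le K$, and are contractible otherwise. Smashing with this space inverts $\varepsilon_H$, and taking $H$-fixed points afterwards gives $\Phi^H$ \cite[II.9]{LMS}. As $\Phi^H$ is symmetric monoidal and left inverse to inflation, we get compatible isomorphisms
\[
h_N(X\wedge E^{-k\lambda})[\varepsilon_H^{-1}]\cong(\Phi^HMU_N)_W^*(X_k).
\]
So it suffices to find a bound for $\Phi^HMU_N$.

First take $M=MU_W\wedge D(\Omega_+)$, and put $X'=U_+\wedge_W(\Phi^HX\wedge\Omega_+)$. Then
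\[
M_W^*(X_0)=h_U(X'\wedge E_+)=h_T(X'\wedge Y_+),
\]
and the kernel of the map to $M_W^*(X_k)$ is the kernel of $e_\chi^k$. By Corollary \ref{cor:torus}, $M$ has a bound $b$. By Proposition \ref{prop:omega}, the same $b$ is a bound for
\[
M_m=MU_W\wedge D\left(\Gr(\rho^{\oplus m})^H_+\right)
\]
for every $m$.

By its construction, $MU_N$ is the homotopy colimit, first over $m$ and then over $j$, of the spectra
\[
\Theta_{j,m}=S^{-j\rho}\wedge\Gr_{j|N|}(\rho^{\oplus m})^{\xi},
\]
where $\xi$ is the tautological bundle. Now $\Phi^H\Theta_{j,m}$ is the Thom spectrum of the virtual complex bundle $\xi^H-j\rho^H$ over $\Gr_{j|N|}(\rho^{\oplus m})^H$. Apply Atiyah duality and the Thom isomorphism to each $W$-orbit of components. This shows that $MU_W\wedge\Phi^H\Theta_{j,m}$ is a finite wedge of suspensions of retracts of $M_m$, so it has bound $b$. Passing to colimits, $MU_W\wedge\Phi^HMU_N$ has bound $b$.

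Finally, inflation gives a ring map $MU_W\to\Phi^HMU_N$. Hence $\Phi^HMU_N$ is a retract of $MU_W\wedge\Phi^HMU_N$, and it too has bound $b$.
\end{proof}

Let $z_1,\dots,z_n$ be the coordinate characters of $T$. Let $\lambda_1,\dots,\lambda_n$ be the associated line bundles on $U/T$, and put $x_i=e(\lambda_i)$.

\begin{cor}\label{cor:local}
Let $X$ be a finite $N$-spectrum. There is a compact free $W$-manifold $E_H$ over $U/T$ such that
\[
h_N(X\wedge U/T_+)[\varepsilon_H^{-1}]\to h_N(X\wedge E_{H+})[\varepsilon_H^{-1}]
\]
is injective on the elements killed by a power of each $x_i$.
\end{cor}

\begin{proof}
We construct $Y_0=*$ and $Y_i=Y_{i-1}\times S(z_i^{\oplus k_i})$ recursively. Write $E_i=U\times_TY_i$ and $A_i=h_N(X\wedge E_{i+})[\varepsilon_H^{-1}]$. By Theorem \ref{thm:uniform}, we can choose $k_i\ge1$ so that $x_i^{k_i}$ kills the $x_i$-power torsion of $A_{i-1}$.

The space $E_i$ is the sphere bundle of $\lambda_i^{\oplus k_i}$ over $E_{i-1}$, so the kernel of $A_{i-1}\to A_i$ is $x_i^{k_i}A_{i-1}$. If $x_i^{k_i}w$ is $x_i$-power torsion, then so is $w$, and thus $x_i^{k_i}w=0$. Hence $A_{i-1}\to A_i$ is injective on $x_i$-power torsion. Take $E_H=E_n$. Since $T$ acts freely on $Y_n$, both $U$ and $W$ act freely on $E_n$.
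\end{proof}

\section{The Completion Theorem}

\subsection{Detecting Torsion on a Finite Complex}

Fix a $G$-CW model of $E\F$ with finite skeleta.

\begin{thm}\label{thm:detect}
Let $X$ be a finite $G$-spectrum. There is a finite subcomplex $E\subseteq E\F$ such that $h_G(X)\to h_G(X\wedge E_+)$ is injective on the elements killed by a power of $\fa_\F$.
\end{thm}

\begin{proof}
For each $H\in\F$, let $E_H$ be given by Corollary \ref{cor:local}. The compact $G$-manifold $\coprod_{H\in\F}G\times_{N_G(H)}E_H$ has isotropy in $\F$, so it maps to a finite subcomplex $E$ of $E\F$. Let $z\neq0$ be killed by a power of $\fa_\F$. It is enough to show that $z$ has nonzero image in $h_{N_G(H)}(X\wedge E_{H+})$ for some $H\in\F$.

Choose a prime $\fp\subseteq R_G$ minimal over the annihilator of $z$. It contains $\fa_\F$, so by Theorem \ref{thm:support} it is supported at some $H\in\F$. We use the notation of \S\ref{sec:fixed} for this $H$.

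Let $\F'$ be the family of subgroups conjugate into $H$. Then $\fa_{\F'}$ is a finitely generated ideal contained in $\fp$. By the minimality of $\fp$, a power of $\fa_{\F'}$ kills $z$ in the localization at $\fp$. Replacing $z$ by $tz$ for a suitable $t\notin\fp$, we may assume that a power of $\fa_{\F'}$ kills $z$ itself. The annihilator of $z$ is still contained in $\fp$.

Let $\pi\colon U/T\to*$ be the projection, and let $z'$ be the image of $\pi^*\Res_N^Gz$ in $h_N(X\wedge U/T_+)[\varepsilon_H^{-1}]$. By Corollary \ref{cor:local}, the following two claims finish the proof.

\smallskip
\noindent(1) \textit{The element $z'$ is nonzero.}

Put $y=x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$ and $s=\pi_!(y)\in MU_N^0$. The group $H$ acts trivially on $U/T$ and on the $\lambda_i$. So $\Res_H^Ns$ is the nonequivariant pushforward of $y$, an element of $MU^0=\Z$. This is $\pm1$, because the corresponding monomial generates the top integral cohomology of the flag manifold.

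If $z'=0$, then $\varepsilon_H^k\,\pi^*\Res_N^Gz=0$ for some $k\ge1$. Multiplying by $y$ and applying $\pi_!$ gives $\varepsilon_H^ks\Res_N^Gz=0$. By Frobenius reciprocity,
\[
\Tr_N^G(\varepsilon_H^ks)\,z=0.
\]
But $\Tr_N^G(\varepsilon_H^ks)\notin\fp$ by Lemma \ref{lem:doublecoset}(b), a contradiction.

\smallskip
\noindent(2) \textit{A power of each $x_i$ kills $z'$.}

Pull the classes of Theorem \ref{thm:chern} back to classes $c_j\in R_N$. They restrict to zero on $H$, because $H\to U$ is trivial. A subgroup of $N$ belonging to $\F'$ either equals $H$ or does not contain $H$. In both cases $\varepsilon_Hc_j$ restricts to zero on it. By Corollary \ref{cor:radical}, a power of $\varepsilon_Hc_j$ lies in $\fa_{\F'}R_N$. Since $\varepsilon_H$ has been inverted, a power of $c_j$ kills $z'$.

By Theorem \ref{thm:chern}, the relation
\[
x_i^n-c_1x_i^{n-1}+\dots+(-1)^nc_n=0
\]
holds in $h_U(U/T_+)=R_T$, and hence in $h_N(U/T_+)$. Thus $x_i^n\in(c_1,\dots,c_n)$, and a power of $x_i$ kills $z'$.
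\end{proof}

\subsection{Proof of the Main Theorem}

By Lemma \ref{lem:nilpotent}, a power of $J_\F$ annihilates $h_G(X\wedge E_+)$ for each finite subcomplex $E\subseteq E\F$. So there is a map of pro-modules
\[
\{h_G(X)/J_\F^mh_G(X)\}_m\to\{h_G(X\wedge E_+)\}_E.
\]

\begin{defn}\label{def:completion}
The \textit{completion theorem holds for $(G,\F)$} if this map is a pro-isomorphism for every finite $G$-spectrum $X$. Explicitly:
\begin{enumerate}
\item For every $m$ there is an $E$ such that the kernel of $h_G(X)\to h_G(X\wedge E_+)$ lies in $J_\F^mh_G(X)$.
\item For every $E$ there is an $E'\supseteq E$ such that $h_G(X\wedge E'_+)$ and $h_G(X)$ have the same image in $h_G(X\wedge E_+)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
The completion theorem holds for every finite group $G$ and every family $\F$. For finite $X$, the $J_\F$-adic and $\fa_\F$-adic topologies on $MU_G^*(X)$ agree, and
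\[
MU_G^*(X)^\wedge_{J_\F}\cong MU_G^*(X\wedge E\F_+).
\]
\end{thm}

\begin{proof}
We first prove (a), with $\fa_\F$ in place of the larger ideal $J_\F$. Given $m$, Corollary \ref{cor:transfer} provides $k\geq1$ such that
\[
M_0:=\sum_{H\notin\F}\Tr_{N_G(H)}^G\left(\varepsilon_H^k\,h_{N_G(H)}(X)\right)\subseteq\fa_\F^mh_G(X).
\]
Consider the stable map
\[
\theta\colon S^0\to Y:=\bigvee_{H\notin\F}G_+\wedge_{N_G(H)}S^{kV_H}
\]
whose component at $H$ is the transfer $S^0\to G/N_G(H)_+$ followed by the zero section. The image of the induced map $h_G(X\wedge Y)\to h_G(X)$ is $M_0$. So if $Z$ is the fiber of $X\wedge\theta$, then $Z$ is finite and $h_G(X)/M_0$ embeds in $h_G(Z)$.

By Frobenius reciprocity, $h_G(X)/M_0$ is killed by the ideal $\fb$ generated by the classes $\Tr_{N_G(H)}^G(\varepsilon_H^k)$ for $H\notin\F$. By Lemma \ref{lem:doublecoset}(b) and Theorem \ref{thm:support}, a prime containing $\fb$ is supported in $\F$, and so contains $\fa_\F$. Since $\fa_\F$ is finitely generated, a power of it lies in $\fb$ and kills $h_G(X)/M_0$.

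Let $E$ be the complex given by Theorem \ref{thm:detect} for $Z$. Suppose that $z\in h_G(X)$ vanishes on $X\wedge E_+$. Its image in $h_G(Z)$ is $\fa_\F$-power torsion and vanishes on $Z\wedge E_+$, so that image is zero. Thus $z\in M_0\subseteq\fa_\F^mh_G(X)$. This proves (a). With Lemma \ref{lem:nilpotent}, it also shows that the two topologies agree.

We turn to (b). Write $\widetilde E$ for the cofiber of $E_+\to S^0$, and consider the exact sequence
\[
h_G(X)\to h_G(X\wedge E_+)\xrightarrow{\delta}h_G(X\wedge\widetilde E).
\]
The image of $\delta$ is killed by a power of $\fa_\F$. By Theorem \ref{thm:detect} for $X\wedge\widetilde E$, it injects into $h_G(X\wedge\widetilde E\wedge E''_+)$ for some finite $E''\subseteq E\F$.

Away from its base point, the finite complex $\widetilde E\wedge E''_+$ has isotropy in $\F$. The fixed points of $\widetilde{E\F}$ under members of $\F$ are contractible. So the composite
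\[
\widetilde E\wedge E''_+\to\widetilde E\to\widetilde{E\F}
\]
is null. By compactness, it is already null as a map to $\widetilde{E'}$ for some finite $E'\supseteq E$. For $w\in h_G(X\wedge E'_+)$, the class $\delta(w|_E)$ is pulled back from $X\wedge\widetilde{E'}$, so it vanishes on $X\wedge\widetilde E\wedge E''_+$. Hence $\delta(w|_E)=0$, and $w|_E$ comes from $h_G(X)$. This proves (b).

By (b), the tower given by the skeleta of $E\F$ is Mittag-Leffler. The Milnor sequence therefore identifies $MU_G^*(X\wedge E\F_+)$ with the limit of this tower, which is the $J_\F$-adic completion.
\end{proof}

\section{Applications to Euler Classes and Bundles}

Let $V\neq0$ be a representation of $G$. The subgroups $H$ with $V^H\ne0$ form a family $\F_V$, and $S(\infty V)=\bigcup_kS(kV)$ is a model for $E\F_V$.

\begin{thm}\label{thm:euler}
Let $X$ be a finite $G$-spectrum. Put $e=e(V)$, $M=h_G(X)$ and $\widehat M=h_G(X\wedge E\F_{V+})$. Then $M$ has bounded $e$-torsion, and the sequence
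\[
0\to M\to M[e^{-1}]\oplus\widehat M\to\widehat M[e^{-1}]\to0
\]
is exact.
\end{thm}

\begin{proof}
The Gysin sequence identifies the cokernel of $M\to h_G(X\wedge S(kV)_+)$ with the kernel of $e^k$ on $M$. Restriction from $S(kV)$ to $S(V)$ induces multiplication by $e^{k-1}$ on these kernels. By Theorem \ref{thm:main}, this map is zero for some $k$. So $\ker e^k=\ker e^{k-1}$, and $e^{k-1}$ kills all $e$-power torsion.

The Tate square of $MU_G$ for $\F_V$ is a homotopy pullback \cite{GMTate}. Its Mayer--Vietoris sequence has the displayed terms, so we need only show that the last map is onto. The kernel of
\[
\widehat M\to h_G(X\wedge E\F_{V+}\wedge S(kV)_+)=h_G(X\wedge S(kV)_+)
\]
is $e^k\widehat M$. By Theorem \ref{thm:main}, the image of this map equals the image of $M$. Thus $M\to\widehat M/e^k\widehat M$ is onto for every $k$, which gives the required surjectivity.
\end{proof}

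Taking $V=\bar\rho_G$ and $X=S^0$, we obtain:

\begin{cor}\label{cor:square}
Let $G$ be a nontrivial finite group, $\mathcal P$ its family of proper subgroups, and $e=e(\bar\rho_G)$. The square
\[
\begin{tikzcd}
MU_G^* \ar[r] \ar[d] & MU_G^*[e^{-1}] \ar[d]\\
MU_G^*(E\mathcal P_+) \ar[r] & MU_G^*(E\mathcal P_+)[e^{-1}]
\end{tikzcd}
\]
is a pullback of graded rings. The kernel of its top map, the geometric fixed point homomorphism, is killed by a single power of $e$.
\end{cor}

Finally, let $\Pi$ be a second finite group, and let $\F$ be the family of subgroups of $G\times\Pi$ which meet $\Pi$ trivially. The $G$-space $B_G\Pi=E\F/\Pi$ classifies $G$-equivariant principal $\Pi$-bundles.

\begin{cor}\label{cor:bundles}
There is an isomorphism $MU_G^*(B_G\Pi_+)\cong(MU_{G\times\Pi}^*)^\wedge_{J_\F}$.
\end{cor}

\begin{proof}
For a $(G\times\Pi)$-complex $Y$, inflation gives a map $MU_G^*(Y/\Pi_+)\to MU_{G\times\Pi}^*(Y_+)$. It is an isomorphism for $Y=(G\times\Pi)/H$ with $H\in\F$, because $H$ maps isomorphically onto its image in $G$. Hence it is an isomorphism for $Y=E\F$, and Theorem \ref{thm:main} applies.
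\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} W.~C. Abram and I.~Kriz, \textit{The equivariant complex cobordism ring of a finite abelian group}, Math. Res. Lett. 22 (2015).

\bibitem{AHJM1} J.~F. Adams, J.-P. Haeberly, S.~Jackowski and J.~P. May, \textit{A generalization of the Atiyah--Segal completion theorem}, Topology 27 (1988).

\bibitem{AHJM2} J.~F. Adams, J.-P. Haeberly, S.~Jackowski and J.~P. May, \textit{A generalization of the Segal conjecture}, Topology 27 (1988).

\bibitem{AS} M.~F. Atiyah and G.~B. Segal, \textit{Equivariant $K$-theory and completion}, J. Differential Geom. 3 (1969).

\bibitem{Brun} M.~Brun, \textit{Witt vectors and equivariant ring spectra applied to cobordism}, Proc. Lond. Math. Soc. 94 (2007).

\bibitem{ChM} V.~Chernousov and A.~Merkurjev, \textit{Motivic decomposition of projective homogeneous varieties and the Krull--Schmidt theorem}, Transform. Groups 11 (2006).

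\bibitem{Com} G.~Comeza\~na, \textit{Calculations in complex equivariant bordism}, in Equivariant Homotopy and Cohomology Theory, CBMS Regional Conf. Ser. in Math. 91, 1996.

\bibitem{CM} G.~Comeza\~na and J.~P. May, \textit{A completion theorem in complex cobordism}, in the same volume.

\bibitem{tD} T.~tom Dieck, \textit{Bordism of $G$-manifolds and integrality theorems}, Topology 9 (1970).

\bibitem{Gl} S.~Glaz, \textit{Commutative Coherent Rings}, Lecture Notes in Math. 1371, 1989.

\bibitem{GMTate} J.~P.~C. Greenlees and J.~P. May, \textit{Generalized Tate cohomology}, Mem. Amer. Math. Soc. 113 (1995).

\bibitem{GM} J.~P.~C. Greenlees and J.~P. May, \textit{Localization and completion theorems for $MU$-module spectra}, Ann. of Math. 146 (1997).

\bibitem{Gro} J.~Groenjes, \textit{The homology of complex equivariant bordism}, arXiv:2601.22303.

\bibitem{Hau} M.~Hausmann, \textit{Global group laws and equivariant bordism rings}, Ann. of Math. 195 (2022).

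\bibitem{HM} M.~Hausmann and L.~Meier, \textit{Invariant prime ideals in equivariant Lazard rings}, arXiv:2309.00850.

\bibitem{HLS} H.-W. Henn, J.~Lannes and L.~Schwartz, \textit{Localizations of unstable $A$-modules and equivariant mod $p$ cohomology}, Math. Ann. 301 (1995).

\bibitem{Hov} M.~Hovey, \textit{Morita theory for Hopf algebroids and presheaves of groupoids}, Amer. J. Math. 124 (2002).

\bibitem{HKL} P.~Hu, I.~Kriz and Y.~Lu, \textit{Coefficients of the $\Sigma_3$-equivariant complex cobordism ring}, preprint.

\bibitem{Ill} S.~Illman, \textit{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983).

\bibitem{Jac} S.~Jackowski, \textit{Families of subgroups and completion}, J. Pure Appl. Algebra 37 (1985).

\bibitem{Kar} N.~A. Karpenko, \textit{Cohomology of relative cellular spaces and of isotropic flag varieties}, St. Petersburg Math. J. 12 (2001).

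\bibitem{Kr} I.~Kriz, \textit{The $\Z/p$-equivariant complex cobordism ring}, Contemp. Math. 239 (1999).

\bibitem{SK} S.~Kriz, \textit{On completion and the evenness conjecture for homotopical equivariant cobordism}, preprint.

\bibitem{Lan1} P.~S. Landweber, \textit{Associated prime ideals and Hopf algebras}, J. Pure Appl. Algebra 3 (1973).

\bibitem{Lan2} P.~S. Landweber, \textit{Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$}, Amer. J. Math. 98 (1976).

\bibitem{LV} M.~La Vecchia, \textit{The local (co)homology theorems for equivariant bordism}, Geom. Topol. 28 (2024).

\bibitem{LMS} L.~G. Lewis, J.~P. May and M.~Steinberger, \textit{Equivariant Stable Homotopy Theory}, Lecture Notes in Math. 1213, 1986.

\bibitem{Li} Y.~Li, \textit{An equivariant Landweber exact functor theorem for abelian compact Lie groups}, arXiv:2609.17519.

\bibitem{Lof} P.~L\"offler, \textit{Bordismengruppen unit\"arer Torusmannigfaltigkeiten}, Manuscripta Math. 12 (1974).

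\bibitem{SchGlobal} S.~Schwede, \textit{Global Homotopy Theory}, Cambridge University Press, 2018.

\bibitem{SchChern} S.~Schwede, \textit{Chern classes in equivariant bordism}, arXiv:2303.12366.

\bibitem{Seg} G.~Segal, \textit{The representation ring of a compact Lie group}, Publ. Math. IH\'ES 34 (1968).

\bibitem{Sin} D.~Sinha, \textit{Computations of complex equivariant bordism rings}, Amer. J. Math. 123 (2001).

\bibitem{Sun} E.~Sun, \textit{The levelwise finite generation of free Tambara functors}, arXiv preprint, August 2025.

\bibitem{Tam} D.~Tambara, \textit{On multiplicative transfer}, Comm. Algebra 21 (1993).

\bibitem{Tok} L.~Tokic, \textit{A family completion theorem for tempered cohomology}, arXiv:2608.02390.

\end{thebibliography}

\end{document}
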